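# Stability of two-dimensional Couette flow between no-slip walls beyond the $\nu^{1/2}$ threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two-dimensional Couette flow between no-slip walls is known to be stable under perturbations of size $c\nu^{1/2}$. Above this size the boundary layer has a large Reynolds number. We prove asymptotic stability, inviscid damping and enhanced dissipation up to the size $c\nu^{1/3}$, in both the periodic and the infinite channel. The data have finite regularity and either have no vorticity near the walls, or are Gevrey regular in $x$ there. For Sobolev data with no condition near the walls, we improve $\nu^{1/2}$ by an almost logarithmic factor.

## 1. Introduction

Let $I=(-1,1)$ and $\Omega=\mathbb X\times I$, with $\mathbb X=\mathbb T$ or $\mathbb R$. A perturbation $u=(u^1,u^2)$ of the Couette flow $(y,0)$ solves
$$\partial_tu+y\partial_xu+(u^2,0)+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{y=\pm1}=0,\tag{1.1}$$
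with periodic pressure if $\mathbb X=\mathbb T$. The transition threshold problem asks how large $u^{in}$ may be, as $\nu\to0$, for the flow to remain stable.

### Known results

For Sobolev data the best known size without walls is $c\nu^{1/3}$ (Masmoudi–Zhao [12]). The exponent $1/3$ is also known for free-slip walls (Wei–Zhang [14] on $\mathbb T$, Chen–Li–Miao [5] on $\mathbb R$) and for Robin walls with fixed friction (He–Niu–Zhao [7]).

For no-slip walls the best known size is $\|u^{in}\|_{H^2}\le c\nu^{1/2}$. This is due to Chen–Li–Wei–Zhang [6] on $\mathbb T$ and to Chen–Li–Miao [4] on $\mathbb R$; see [1, 9] for other shear flows. To my knowledge no larger size was known, even for analytic data.

The obstacle is the boundary layer. A perturbation of size $\varepsilon$ creates a layer of width $\nu^{1/2}$ and Reynolds number
$$R=\varepsilon\nu^{-1/2}.$$
Bian, Grenier, Masmoudi and Zhao [3] showed that this layer is unstable for $\varepsilon=\nu^\gamma$, $\gamma<1/2$, even for compactly supported data. They allow a force of size $\nu^N$ and assume a numerically checked spectral claim. On this basis $1/2$ is regarded as the sharp exponent [1, 3, 7].

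### New results

Write $f=\int f_k(y)e^{ikx}dk$, where $dk$ is counting measure if $\mathbb X=\mathbb T$. Put
$$\omega=\partial_yu^1-\partial_xu^2,\qquad \rho=1-|y|,\qquad \langle k\rangle=1+|k|,\qquad \beta_k=\nu+\nu^{1/3}\min(1,|k|)^{2/3}.$$
Let $e^{c_1t\beta}$ be the Fourier multiplier with symbol $e^{c_1t\beta_k}$. Initial velocities are divergence free and lie in $H^1_0(\Omega)$.

**Theorem 1.** *Fix $0<\eta\le10^{-3}$. There are $\nu_0,c_0,c_1,C>0$, depending only on $\eta$, with the following property. Let $\nu\le\nu_0$ and $\sup_k\langle k\rangle^{11}\|\omega^{in}_k\|_{W^{2,\infty}(I)}\le\varepsilon$. Assume one of the following.*

- *(a) $\varepsilon\le c_0\nu^{1/3}$, and $\omega^{in}=0$ where $\rho<\nu^{1/6}$.*
- *(b) $\varepsilon\le c_0\nu^{1/3}$, and $|\partial_y^i\omega^{in}_k|\le\varepsilon\exp(-|k|^{1/3+\eta})$ for $i\le2$ where $\rho<\nu^{1/6}$.*
- *(c) $\varepsilon\le\nu^{1/2}(\log\frac1\nu)^{1-3\eta}$, with no further condition.*

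*Then the solution of (1.1) satisfies*
$$\sup_{t\ge0}\Big(\|e^{c_1t\beta}u\|_{L^2\cap L^\infty}+\|e^{c_1t\beta}\rho^{1/2+\eta}\omega\|_{L^2}\Big)+\|\partial_xu\|_{L^2(0,\infty;L^2)}\le C\varepsilon.\tag{1.2}$$
*If $\mathbb X=\mathbb T$, the nonzero modes also satisfy*
$$\|u_{\ne}(t)\|_{L^2}\le C\varepsilon\langle t\rangle^{-1+9\eta}e^{-c_1\nu^{1/3}t/2}.\tag{1.3}$$

The norm in the hypothesis is bounded by a multiple of $\|\omega^{in}\|_{W^{14,1}}$, and on $\mathbb T$ by a multiple of $\|\omega^{in}\|_{H^{14}}$. I have not tried to minimize the number of derivatives.

All three cases follow from one statement. Set
$$n_k=\min(1,\nu^{1/2}\langle k\rangle),\qquad m_k=n_k^{1-5\eta},\qquad \chi=(1-\nu^{-1/6}\rho)_+ .$$

**Theorem 2.** *Fix $0<\eta\le10^{-3}$. There are $\nu_0,c_0,c_1,K_0,C>0$ with the following property. Let $\nu\le\nu_0$, $\varepsilon\le c_0\nu^{1/3}$, $\Lambda=K_0R^{1+2\eta}$, and suppose*
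$$e^{\Lambda\chi(y)m_k}|\partial_y^i\omega^{in}_k(y)|\le\varepsilon\langle k\rangle^{-10}\qquad(i=0,1,2).\tag{H}$$
*Then (1.2) and (1.3) hold. Moreover, let $u^{app}$ be the explicit flow of Section 4, made of transported vorticity and Stokes layers. For all $t\geq0$, the error $v=u-u^{app}$ and its vorticity $\varpi$ satisfy*
$$\|e^{c_1t\beta}\rho^{1/2+\eta}\varpi\|_{L^2}+\|e^{c_1t\beta}v\|_{L^2}+\nu^{1/12}\|e^{c_1t\beta}v\|_{L^\infty}\le C\varepsilon\nu^{1/3-3\eta}.\tag{1.4}$$

*Proof of Theorem 1 from Theorem 2.* We check (H) with $\varepsilon$ replaced by a constant multiple. Case (a) is contained in (b). In case (b) let $s=\frac13+\eta$. Then
$$\Lambda m_k\le K_0R^{1+2\eta}\nu^{s/2}\langle k\rangle^s\le\tfrac12\langle k\rangle^s$$
for small $\nu$, which suffices.

In case (c), $\Lambda\le\frac14\log\frac1\nu$ for small $\nu$. So $\Lambda m_k\le\log\langle k\rangle$ if $\langle k\rangle\ge\nu^{-1/4}$, and $\Lambda m_k\le1$ otherwise. ∎

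The same computation applies with $\exp(-|k|^s)$ in (b), $0<s\le\frac13$. It gives stability for $\varepsilon\le\nu^\gamma$ whenever $\gamma>(1-s)/2$.

There is no conflict with [3]. A force of size $\nu^N$ can excite wavenumbers $|k|\sim\nu^{-1/2}$ inside the layer, and (H) excludes this for the unforced equation. In view of [3], I do not expect (1.4) to hold at size $\nu^{1/3}$ without a condition near the walls. No instability is proved here.

### Method

We measure vorticity in the norm $\|\rho^{1/2-\eta}\,\cdot\|_{L^2}$, which is almost independent of the width of a boundary layer. In this norm $u^{app}$ has residual $O(\nu^{2/3-2\eta})$.

A pointwise bound for the response of the walls shows that the layer amplifies wavenumber $k$ at a rate of at most about $\varepsilon\min(|k|,\nu^{-1/2})/t$, and essentially only within distance $1/|k|$ of the wall. A time-decreasing weight concentrated near the wall absorbs this growth. Singular integral multipliers control the interior.

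The following ingredients come from earlier work:

- the quasi-linear approximation and the idea of treating each echo separately, from [14];
- the splitting into a Dirichlet part and a corrector, from [6];
- the operators $J_\kappa$, from [2], with variants in [7];
- the use of extra regularity only near the wall, from work on the inviscid limit [8, 10].

The only nonstandard result used without proof is Romanov's bound (3.3).

## 2. Notation and the weight

The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(I)$, a prime is $\partial_y$, and $\Delta_k=\partial_y^2-k^2$. On $H_0^1(I)$ put $\|f\|_{1,\kappa}^2=\|f'\|^2+\kappa^2\|f\|^2$, with dual norm $\|\cdot\|_{-1,\kappa}$. We use Hardy's inequality $\|f/\rho\|\lesssim\|f'\|$ freely. In convolutions, always $k=j+l$.

Implicit constants depend only on $\eta$. A small $c_1$ and a large $K$ are fixed at the end, and $\nu_0$ is chosen after $K$. We assume $\varepsilon\le\nu^{1/3}$, so $R\le\nu^{-1/6}$. Set
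$$\alpha=\tfrac12-\eta,\qquad T_0=\nu^{-3/20},\qquad k_0=(\nu T_0)^{-1/2}=\nu^{-17/40},$$
$$\mu_k=\nu\langle k\rangle^2+(\nu k^2)^{1/3},\qquad \delta_k=(\nu/\mu_k)^{1/2},\qquad d_k=\nu\langle k\rangle^2+\min\big((\nu k^2)^{1/3},T_0^{-1}\big).$$
Then
$$\beta_k\le d_k\le\mu_k\lesssim T_0d_k,\quad \nu^{1/2}|k|\le\min(\mu_k,T_0^{1/2}d_k),\quad \langle k\rangle\delta_k\le1,\quad |k|\delta_k\le(\nu k^2)^{1/3}.\tag{2.1}$$

The Dirichlet Green function of $-\Delta_k$ is
$$G_k(y,y_1)=\frac{\sinh k(1+\min(y,y_1))\,\sinh k(1-\max(y,y_1))}{k\sinh2k}.$$
With $\rho_1=\rho(y_1)$, it satisfies
$$|\partial_yG_k|+(\rho^{-1}+\langle k\rangle)G_k\lesssim e^{-|k||y-y_1|}\min\big(1,\langle k\rho\rangle\rho_1/\rho\big).\tag{2.2}$$

Define
$$a(t)=\langle t\rangle^{\eta-1}e^{-\nu t/4},\qquad \lambda(t)=K\int_t^\infty(Ra)^{1+2\eta},\qquad A_k=\langle\nu^{1/6}k\rangle\,e^{\lambda(t)\chi(y)m_k+c_1\beta_kt}.$$
Note that $\|a\|_{L^1}\lesssim\nu^{-\eta}$ and $\|a\|_{L^2}\lesssim1$. We take $K_0=K\int_0^\infty\langle t\rangle^{(\eta-1)(1+2\eta)}dt<\infty$, so that $\lambda\le\Lambda$.

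For small $\nu$ we have $\Lambda m_k\le\nu^{3/10}\langle k\rangle$. The functions $m_k$, $\beta_k$ and $\log\langle\nu^{1/6}k\rangle$ are even and subadditive, and $\beta_k$ is constant for $|k|\ge1$. This gives:

- **(A1)** $A_k$ is nonincreasing in $\rho$. Also $|\partial_y\log A_k|\le\nu^{1/8}\langle k\rangle$ and $\rho|\partial_y\log A_k|\le\nu^{1/6}\langle k\rangle$.
- **(A2)** $A_k\le2\langle\nu^{1/6}\min(|j|,|l|)\rangle^{-1}A_jA_l$, and $|\partial_y\log(A_k/A_j)|\le\langle l\rangle$.
- **(A3)** $|A_k/A_j-1|\lesssim\big(\nu^{1/6}\langle l\rangle+\beta_lt\,1_{|j|\le\langle l\rangle}\big)A_l$.

**Lemma 3.** *Let $f\in H^2\cap H_0^1$, $W=\rho^\alpha A_kf$ and $Z\in H^1_0$. Then*
$$-\mathrm{Re}(\rho^\alpha A_k\Delta_kf,W)\gtrsim\|W\|_{1,\langle k\rangle}^2,\qquad |(\rho^\alpha A_k\Delta_kf,Z)|\lesssim\|W\|_{1,\langle k\rangle}\|Z\|_{1,\langle k\rangle}.$$

*Proof.* Put $g=A_kf$ and $\ell=\partial_y\log A_k$. Integrating by parts, the first expression equals
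$$\int\rho^{2\alpha}\big(|g'|^2+(k^2-\ell^2)|g|^2\big)-\int\big(\tfrac12(\rho^{2\alpha})''+\ell(\rho^{2\alpha})'\big)|g|^2 .$$
Here $-\frac12(\rho^{2\alpha})''\ge2\alpha\eta\rho^{2\alpha-2}$. By (A1), $\ell(\rho^{2\alpha})'\le0$ and $\ell^2\le\nu^{1/4}\langle k\rangle^2$. This proves the first bound. The second follows from one integration by parts, the bound $|\partial_y\log(\rho^\alpha A_k)|\le\rho^{-1}+\langle k\rangle$, and Hardy's inequality. ∎

## 3. The response of the walls

For $f\in L^2(I)$ let $\psi^f=\Delta_k^{-1}f$, with Dirichlet conditions. Its slip is
$$Sf=\big(\pm\partial_y\psi^f(\pm1)\big)_\pm=\Big(\int_I\frac{\sinh k(1\pm y)}{\sinh2k}f\,dy\Big)_\pm\in\mathbb C^2 .$$

**Lemma 4.** *There is $c_2>0$ such that the following holds for small $\nu$ and all $k\ne0$. Let $b\in C_tL^2$ solve $(\partial_t+iky-\nu\Delta_k)b=0$ with $b(0)=0$ and $Sb=g\in H^1_{loc}$. Put*
$$B=\rho|b|+\rho^2|b'|+|\partial_y\psi^b|+|\psi^b|/\rho .$$
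*Then, for $0<\sigma\le1$,*
$$B(t,y)\lesssim e^{-c_2|k|\rho}\int_0^t\Big(\frac{\sqrt{\nu\tau}}\rho\Big)^\sigma e^{-c_2\mu_k\tau}|g(t-\tau)|\frac{d\tau}\tau,\tag{3.1}$$
$$|\partial_y\psi^b(t,y)|\lesssim\nu^{-\eta}\int_0^t\min\Big(\frac{\sqrt{\nu\tau}}\rho,\frac\rho{\sqrt{\nu\tau}}\Big)^\eta e^{-c_2\mu_k\tau}|g(t-\tau)|\frac{d\tau}\tau.\tag{3.2}$$

We need two facts about the Airy function. Let $\mathcal A(z)=\int_{e^{i\pi/6}z}^\infty\mathrm{Ai}$. Romanov [13] showed that $\mathcal A$ has no zeros in $\mathrm{Im}\,z\le0$, and that the supremum of $\mathrm{Re}(\mathcal A'/\mathcal A)$ there is $-0.4843\ldots$ (see also [4, Appendix B]). Hence
$$|\mathcal A(z+x)/\mathcal A(z)|\le e^{-0.48x}\qquad(\mathrm{Im}\,z\le0,\ x\ge0).\tag{3.3}$$
Classically [11], $\mathrm{Ai}(\zeta)\sim(2\sqrt\pi)^{-1}\zeta^{-1/4}e^{-\frac23\zeta^{3/2}}$ in closed sectors that avoid the negative axis. Also $|\mathrm{Ai}^{(i)}(\zeta)|\lesssim\langle\zeta\rangle^{(2i-1)/4}e^{-\frac23\mathrm{Re}\,\zeta^{3/2}}$ on $\mathbb C$ for $i=0,1$.

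*Proof.* By conjugation take $k>0$. For $s\in\mathbb C$ define $p_\pm>0$ by $\nu p_\pm^2=\mu_k+|s\pm ik|$. Let $p=\min p_\pm$, so $p\ge\langle k\rangle$.

**Step 1.** We claim there is $c_*>0$ with this property. If $\nu\le c_*$ and $\mathrm{Re}\,s\ge-c_*\nu p^2$, then every solution of $\nu\Delta_kf=(s+iky)f$ satisfies
$$|f|+\rho|f'|\le c_*^{-1}|Sf|\sum_\pm p_\pm e^{-c_*p_\pm(1\mp y)}.\tag{3.4}$$
Otherwise there is a sequence of counterexamples with $c_*\to0$. We pass to subsequences freely.

Put $L=(k/\nu)^{1/3}$ and $r=1+y$. The equation becomes
$$f_{rr}=(\Xi+iL^3r)f,\qquad \Xi=k^2+(s-ik)/\nu .$$
It is solved by $\mathrm{Ai}(e^{i\pi/6}(z+Lr))$, where $z=-i\Xi/L^2$. At the upper wall, with $r=1-y$, the function $\bar f$ solves the same equation with $\bar s$ in place of $s$.

*Case 1: $p\to\infty$.* Since $\mathrm{Re}\,\Xi\ge k^2-o(p^2)$, we have $p_-^2\sim L^2+|\Xi|$. We find a solution $f_-$ on $r\ge0$ with
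$$|f_-|+r|f_-'|\lesssim p_-e^{-cp_-r},\qquad\Big|\int_0^\infty e^{-kr}f_-\,dr\Big|\gtrsim1.\tag{3.5}$$

Suppose first that $z$ converges. Its limit lies in $\mathrm{Im}\,z\le0$, we have $L\sim p_-$, and we may assume $k/L\to\kappa<\infty$. Take $f_-=-\partial_rE_-$, where $E_-(r)=\mathcal A(z+Lr)/\mathcal A(z)$. The upper bound follows from the decay of $\mathrm{Ai}$. The integral equals $1-k\int_0^\infty e^{-kr}E_-\,dr$. By (3.3), its limit has modulus at least $1-\kappa/(\kappa+0.48)>0$.

Suppose next that $|z|\to\infty$. Let $\zeta=e^{i\pi/6}z$ and take
$$f_-=\Xi^{1/2}\,\mathrm{Ai}(\zeta+e^{i\pi/6}Lr)/\mathrm{Ai}(\zeta).$$
Here $\arg\zeta$ lies within $o(1)$ of $[-\frac{5\pi}6,\frac\pi6]$, and
$$\mathrm{Re}(\zeta+e^{i\pi/6}x)^{3/2}-\mathrm{Re}\,\zeta^{3/2}\gtrsim x|\zeta|^{1/2}\qquad(x\ge0).$$
To see this, scale to $|\zeta|=1$. In the exact sector, the $x$-derivative of the left side is at least $|1-x|^{1/2}$. After an $o(1)$ rotation, the derivative stays bounded below for $x\le\frac12$ and for $x\ge2$. Uniform continuity covers $\frac12\le x\le2$.

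The Airy bounds now give the first part of (3.5). For bounded $p_-r$ the asymptotics give $f_-=\Xi^{1/2}(e^{-\Xi^{1/2}r}+o(1))$. So the integral in (3.5) is $\Xi^{1/2}/(\Xi^{1/2}+k)+o(1)$. Since $k\lesssim|\Xi|^{1/2}$, this proves (3.5).

Construct $f_+$ in the same way. For $0\le r\le2$,
$$\frac{\sinh kr}{\sinh2k}\le\frac r2,\qquad \frac{\sinh k(2-r)}{\sinh2k}=e^{-kr}+O(r).$$
Hence the matrix $(Sf_+,Sf_-)$ is within $O(1/p)$ of a diagonal matrix with bounded inverse. So $f_\pm$ form a basis and (3.4) holds with a fixed constant, a contradiction.

*Case 2: $p$ is bounded.* This case adapts the two low-frequency arguments of [4]. Now $L$ and $s/\nu$ converge, and $k\to0$. Normalize the counterexamples in $C^1$. In the limit we get $f\ne0$ with
$$f''=(s_0+iL^3y)f,\qquad \mathrm{Re}\,s_0\ge0,\qquad\int_I(1\pm y)f=0 .$$
Thus $f=\varphi''$ with $\varphi\in H^2_0$. Since $\varphi'$ is periodic with mean zero, $\|\varphi'\|\le\|\varphi''\|/\pi$. Also $\|\varphi\|\le\frac2\pi\|\varphi'\|$. Testing the equation with $\varphi$ gives
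$$\|\varphi''\|^2\le L^3\|\varphi'\|\|\varphi\|\le2\pi^{-3}L^3\|\varphi''\|^2 .$$
So $L^3\ge\pi^3/2$, and therefore $0.48L>1$.

Now use $f_\pm=-\partial_rE_\pm$, and put $H_\pm=\frac12\int_0^2E_\pm\,dr$. The limiting determinant of $(Sf_+,Sf_-)$ is
$$1-E_+(2)E_-(2)-H_+(1-E_-(2))-H_-(1-E_+(2)).$$
By (3.3) its modulus is at least $(1-e^{-1.92L})(1-\frac1{0.48L})>0$. Hence $f=0$, a contradiction. This proves (3.4).

**Step 2.** In the region of Step 1, let $\Phi(s,y)$ be the pair of solutions with $S\Phi=\mathrm{Id}$. It is holomorphic in $s$. Put $\Psi=\Delta_k^{-1}\Phi$. By (3.4), (2.2) and $p\ge\langle k\rangle$,
$$\rho|\Phi|+\rho^2|\Phi'|+|\Psi'|+|\Psi|/\rho\lesssim e^{-ck\rho}(1+p\rho)^{-1}.$$
By the Laplace transform and uniqueness for the linearized Navier–Stokes equations, $b$ is the time convolution of $g$ with $\frac1{2\pi i}\int_{\mathcal C}e^{s\tau}\Phi\,ds$. Choose the contour
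$$\mathcal C:\quad\mathrm{Re}\,s=\tau^{-1}-\tfrac{c_*}2(\mu_k+\xi),\qquad\xi=\min_\pm|\mathrm{Im}\,s\pm k| .$$
On $\mathcal C$ we have $\nu p^2\sim\tau^{-1}+\mu_k+\xi$, and $\int_{\mathcal C}|e^{s\tau}||ds|\lesssim\tau^{-1}e^{-c_*\mu_k\tau/2}$. This gives (3.1).

For (3.2), note that $\Psi'(s,\pm1)$ does not depend on $s$, so it can be subtracted inside the contour integral. At the wall nearest to $y$,
$$|\Psi'(s,y)-\Psi'(s,\pm1)|\lesssim\min(1,\rho\max p_\pm)\lesssim(\nu^{-1/2}p\rho)^\eta .$$
Combine the resulting kernel bound with the previous one for $\sigma=\eta$. ∎

**The mode $k=0$.** Let $V$ solve $V_t=\nu V''$ with zero initial data and boundary values $g$. Then (3.1) and (3.2) hold with $\partial_y\psi^b:=V$ and $b=V'$, and with the term $|\psi^b|/\rho$ omitted. This is Step 2 applied to the explicit symbols $\sinh(\sqrt{s/\nu}(1\pm y))/\sinh(2\sqrt{s/\nu})$. Below, the undifferentiated $\psi_k^b$ is only needed when multiplied by $k$.

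## 4. The approximate solution

If $\mathbb X=\mathbb R$, let $\bar u=0$. If $\mathbb X=\mathbb T$, let $\bar u(t,y)$ solve $\bar u_t=\nu\bar u''$ with Dirichlet conditions, starting from the $x$-average of $u^{in,1}$. Put $U=y+\bar u$ and $U_0=U(0,\cdot)$. By (H) and the maximum principle for $\bar u''$,
$$\|\bar u\|_{W^{2,\infty}}+\|U_0-y\|_{W^{3,\infty}}\lesssim\varepsilon,\qquad|\bar u|\lesssim\varepsilon\rho,\qquad|U-U_0|\lesssim\varepsilon\nu t .$$

For $l\ne0$ let $\varphi_l=\Delta_l^{-1}(\omega_l^{in}e^{-ilU_0t})$. Let $V_l^\pm(t,r)$ be the bounded solution on $r>0$ of
$$V_t=\nu V_{rr},\qquad V|_{t=0}=0,\qquad V|_{r=0}=h_l^\pm(t):=e^{\pm ilt}\partial_\rho\varphi_l(t,\pm1).$$
The no-slip condition on $u^{in}$ gives $h_l^\pm(0)=0$. Put $\Pi_l^\pm=\int_0^rV_l^\pm$. Fix a smooth $\chi_0$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
$$\varphi_l^S=-e^{\mp ilt}\chi_0(\rho)\Pi_l^\pm(t,\rho)\quad(\pm y\ge0),\qquad e_l=e^{-\nu l^2t^3/3-\nu t},\qquad\tilde\psi_l=e_l(\varphi_l+\varphi_l^S),$$
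and $\tilde\psi_0=0$.

The field $\tilde u=(\partial_y\tilde\psi,-\partial_x\tilde\psi)$ is real and vanishes on the walls. Its vorticity is $\tilde\omega=\omega^E+\omega^S$, where
$$\omega_l^E=e_l\omega_l^{in}e^{-ilU_0t},\qquad \omega^S_l=e_l\Delta_l\varphi_l^S.$$
Set $u^{app}=(\bar u,0)+\tilde u$, so that $u^{app}(0)=u^{in}$. The residual is
$$\mathcal E=(\partial_t+U\partial_x-\nu\Delta)\tilde\omega+\tilde u\cdot\nabla\tilde\omega+\tilde u^2\bar u''.$$

Let $\varepsilon_l(t)=\varepsilon\langle l\rangle^{-5}e^{-\beta_lt/2}1_{l\ne0}$ and $a_l=\varepsilon_l\langle lt\rangle^{\eta-1}$. For both choices of $\mathbb X$,
$$\int\langle l\rangle^2\langle\beta_lt\rangle a_l\,dl\lesssim\varepsilon a,\qquad\int\langle l\rangle\varepsilon_l\,dl\lesssim\varepsilon\langle\nu^{1/3}t\rangle^{-3/2},\qquad\|\varepsilon_l\|_{L^2_l}\lesssim\varepsilon\langle\nu^{1/3}t\rangle^{-3/4}.\tag{4.1}$$

**Lemma 5.** *Let $c_1\le\frac14$, and write $\partial_y\omega_l^E=e^{-ilty}f_l$. Then*
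$$A_l\Big(|\tilde u_l^1|+\frac{|\tilde u_l^2|}\rho\Big)\lesssim\frac{a_l\,\rho}{\rho+\sqrt\nu},\qquad A_l|\tilde u_l^2|\lesssim\frac{a_l}{\langle t\rangle},\tag{4.2}$$
$$A_l\big(|\omega_l^S|+\rho|\partial_y\omega_l^S|\big)\lesssim\frac{a_l}{\rho+\sqrt\nu},\tag{4.3}$$
$$A_l|\omega_l^E|\lesssim\varepsilon_l,\qquad A_l(|f_l|+|f_l'|)\lesssim\varepsilon_l\min(\langle t\rangle,\nu^{-1/3}),\tag{4.4}$$
$$\int_0^\infty\|\rho^\alpha A_k\mathcal E_k\|_{L^2_{k,y}}\,dt\lesssim\varepsilon\nu^{1/3-2\eta}.\tag{4.5}$$

*Proof.* Put $D_l(y)=\varepsilon\langle l\rangle^{-10}e^{-\Lambda\chi m_l}$. Since $e_l\lesssim e^{-\beta_lt}$, we have $A_le_lD_l\lesssim\langle l\rangle^{-4}\varepsilon_le_l^{1/4}$. So we may lose four powers of $\langle l\rangle$. The spare factor $e_l^{1/4}$ absorbs any power of $\nu t+\nu l^2t^3$, so we may also use
$$\nu t\langle lt\rangle^2\lesssim1,\qquad\langle lt\rangle\lesssim\nu^{-1/3}\langle l\rangle^{1/3}.\tag{4.6}$$
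With this convention, (4.4) follows by differentiation.

*Interior part.* Integrate by parts in $\varphi_l=-\int G_l\,\omega_l^{in}e^{-ilU_0t}dy_1$, twice for $\varphi_l$ and once for $\varphi_l'$. Use (2.2) and
$$\partial_{y_1}^2G_l=l^2G_l-\delta(y-y_1),\qquad \partial_y\partial_{y_1}G_l=\delta(y-y_1)+O(\langle l\rangle e^{-|l||y-y_1|}).$$
As in (A1), $e^{-|l||y-y_1|}D_l(y_1)\lesssim e^{-\langle l\rangle|y-y_1|/2}D_l(y)$. Therefore
$$|\varphi_l|\lesssim D_l\langle lt\rangle^{-2},\qquad|\varphi_l'|+|l|^{-1}|\partial_t\varphi_l'|\lesssim D_l\langle lt\rangle^{-1},\qquad|\varphi_l''|\lesssim D_l .$$

*Stokes layers.* Use the variables $s=|l|t$ and $z=r\sqrt{|l|/\nu}$. Then $V=\mathcal K*h$, where
$$\mathcal K=z(4\pi\tau^3)^{-1/2}e^{-z^2/4\tau},\qquad |h|+|h_s|\lesssim D_l(\pm1)\langle s\rangle^{-1}.$$
For $\tau\le s$ and $i\le2$,
$$|z^i\partial_z^i\mathcal K|\lesssim e^{-z^2/16s}\cdot z\tau^{-3/2}e^{-z^2/16\tau}.$$
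The last factor is $O(1/\tau)$ and has bounded integral in $\tau$. Splitting the convolution at $\tau=s/2$ bounds $V$, $zV_z$ and $z^2V_{zz}$. The same argument bounds $V_{zz}=\mathcal K*h_s$, and then $V_z$ for $z\le1$ by integration. In the original variables,
$$|V|+\big(r+\sqrt{\nu/|l|}\big)(|V_r|+r|V_{rr}|)\lesssim D_l(\pm1)\langle lt\rangle^{\eta-1}e^{-r^2/16\nu t}.$$
Since $D_l(\pm1)\le D_l(y)$, we get $|\varphi_l^S|\lesssim D_l\langle lt\rangle^{\eta-1}\min(\rho,\sqrt{\nu t})$ and
$$|\Delta_l\varphi_l^S|+\rho|\partial_y\Delta_l\varphi_l^S|\lesssim\langle l\rangle^2D_l\langle lt\rangle^{\eta-1}\frac{\min(1,\sqrt{\nu t}/\rho)}{\rho+\sqrt\nu}.\tag{4.7}$$
This proves (4.3). Using (4.6), we also obtain
$$A_l\big(\langle lt\rangle|\tilde\psi_l|+|\tilde\psi_l'|+\sqrt\nu|\tilde\psi_l''|\big)\lesssim a_l/\langle l\rangle.$$
Now (4.2) follows, because $\tilde\psi_l=\tilde\psi_l'=0$ on the walls and $|l|/\langle lt\rangle\le\langle l\rangle/\langle t\rangle$.

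*Residual.* We use
$$\|\rho^\alpha/(\rho+\sqrt\nu)\|\lesssim\nu^{-\eta/2},\qquad \|\rho^\alpha\min(1,h/\rho)\|\lesssim h^{1-\eta}.$$
By (A2), (4.1)–(4.4) and Young's inequality, the last two terms of $\mathcal E$ have weighted norm $O(\varepsilon^2\nu^{-\eta/2}a)$. Their time integral is $O(\varepsilon^2\nu^{-2\eta})$.

For the linear term, $(\partial_t+ilU-\nu\Delta_l)\omega_l^E$ equals $e_le^{-ilU_0t}$ times
$$\big(\nu l^2t^2(U_0'^2-1)+il(U-U_0)+\nu(l^2-1)+i\nu ltU_0''\big)\omega_l^{in}+2i\nu ltU_0'\partial_y\omega_l^{in}-\nu\partial_y^2\omega_l^{in}.$$
After multiplication by $A_l$, this term is $O(\varepsilon_l\nu\langle lt\rangle)$.

Next, $(\partial_t-\nu\partial_r^2)\Pi=-\nu V_r(t,0)$. So $(\partial_t+ilU-\nu\Delta_l)\omega_l^S$ equals
$$\nu e_le^{\mp ilt}(\partial_r^2-l^2)\big[\chi_0V_r(t,0)+2\chi_0'V+\chi_0''\Pi\big]+\big(il(U\mp1)+\nu(l^2-l^2t^2-1)\big)\omega_l^S ,$$
and $|U\mp1|\lesssim\rho$. By (4.7) and (4.6), the weighted $L^2(I)$ norm of the whole linear term is at most a constant times
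$$a_l\Big(\sqrt{\nu|l|}+|l|(\nu t)^{(1-\eta)/2}+\nu^{1-\eta/2}\langle lt\rangle^2\Big)\lesssim\varepsilon_l\,\nu^{-\eta/2}t^{-1}(\nu t)^{1/2-\eta}.$$
Take the $L^2_l$ norm using (4.1), and integrate in $t$. The result is $O(\varepsilon\nu^{1/3-7\eta/6})$. ∎

## 5. Decomposition of the error

The solution of (1.1) is global, with $u\in C_tH^2\cap L^2_{t,loc}H^3$. Let $v=u-u^{app}$, with vorticity $\varpi$, and let $\mathcal L=\partial_t+y\partial_x-\nu\Delta$. Define $w$ and $b$ by
$$\mathcal Lw=\mathcal L\varpi,\qquad w|_{y=\pm1}=0,\qquad w(0)=0,\qquad b=\varpi-w .$$
Since $\mathcal L\varpi\in L^2_{t,loc}L^2$, we have $w\in C_tH^1_0\cap L^2_tH^2\cap H^1_tL^2$ locally in time. This justifies the computations below, because $A_k\le C(\nu,t)\langle k\rangle$.

For $k\ne0$, Lemma 4 applies to $b_k$ with $g=-Sw_k$, and $v_k=(\partial_y,-ik)(\psi_k^w+\psi_k^b)$.

For $k=0$ on $\mathbb T$, the function $\partial_t\psi_0^w-\nu w_0+(u^1u^2)_0$ is affine in $y$ and vanishes at the walls, so it is zero. Hence $v_0^1-\partial_y\psi_0^w$ solves the heat equation, and the $k=0$ version of Lemma 4 applies to it.

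The equation for $w$ is $(\partial_t+U\partial_x-\nu\Delta)w=-F$, where
$$F=\mathcal E+\tilde u\cdot\nabla w+(\tilde u\cdot\nabla b+v\cdot\nabla\omega^S)+v\cdot\nabla\omega^E+(\bar u\,\partial_xb+v^2\bar u'')+v\cdot\nabla\varpi.\tag{5.1}$$

Let $B_k$ be as in Lemma 4, and put
$$W_k=\rho^\alpha A_kw_k,\qquad P_k=|\partial_y\psi_k^w|+(\rho^{-1}+\langle k\rangle)|\psi_k^w|,\qquad q_k=\langle k\rho\rangle^{-1/2},$$
$$N_k(t)=\|q_kW_k(t)\|+\int_0^t(\mu_k\tau)^{\eta/4}e^{-c_2\mu_k\tau/4}\|q_kW_k(t-\tau)\|\frac{d\tau}\tau,\qquad Y_k=\|W_k\|+\langle k\rangle^{-\eta}N_k .$$

**Lemma 6.** *Let $c_1\le c_2/2$. For $2\eta\le\gamma\le1$, $\eta/2\le\sigma\le1$ and $q\in\{1,q_k\}$,*
$$\|qA_kP_k\|_{L^\infty}\lesssim\langle k\rangle^{-\eta}\|qW_k\|,\qquad\|\rho^{\alpha+\gamma-1}qA_kP_k\|\lesssim\langle k\rangle^{-\gamma}\|qW_k\|,\tag{5.2}$$
$$A_kB_k\lesssim\langle k\rangle^{-\eta}(\delta_k/\rho)^\sigma e^{-c_2|k|\rho}N_k,\qquad\|\rho^{\alpha+\gamma-1}\langle k\rho\rangle A_kB_k\|\lesssim\langle k\rangle^{-\gamma}N_k,\tag{5.3}$$
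$$\|\rho^\alpha A_k\psi_k^w\|_{1,\langle k\rangle}\lesssim\|W_k\|_{-1,\langle k\rangle}.\tag{5.4}$$
*For every nonincreasing $\phi(t)\ge0$,*
$$\int_0^T\phi N_k^2\,dt\lesssim\int_0^T\phi\|q_kW_k\|^2dt,\qquad\sup_{t\le T}\|Y\|_{L^2_k}\lesssim\nu^{-\eta}\sup_{t\le T}\|W\|_{L^2_{k,y}}.\tag{5.5}$$

*Proof.* By (2.2) and (A1),
$$qA_kP_k\lesssim\int e^{-\langle k\rangle|y-y_1|/4}\rho_1^{-\alpha}|qW_k|\,dy_1.$$
Since $2\alpha<1$, Cauchy–Schwarz gives
$$(qA_kP_k)^2\lesssim\langle k\rangle^{-2\eta}\langle k\rho\rangle^{-2\alpha}\int e^{-\langle k\rangle|y-y_1|/4}|qW_k|^2dy_1 .$$
This is the first bound in (5.2). For the second, multiply by $\rho^{2(\alpha+\gamma-1)}$ and integrate in $r=\langle k\rangle\rho$. The function $r^{2(\alpha+\gamma-1)}\langle r\rangle^{-2\alpha}$ is integrable near $0$ and bounded for $r\ge1$.

At the walls, (5.2) gives $A_k(\pm1)|Sw_k|\lesssim\langle k\rangle^{-\eta}\|q_kW_k\|$. Also $A_k(t,y)\le e^{c_1\mu_k\tau}A_k(t-\tau,\pm1)$. So (3.1) gives the first bound in (5.3). The second follows with $\sigma=\eta/2$ and $\delta_k\le\langle k\rangle^{-1}$.

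Lemma 3 with $f=\psi_k^w$ gives (5.4).

The kernel in $N_k$ has bounded integral, and $\phi(t)\le\phi(t-\tau)$. This gives the first part of (5.5). Finally, $\langle k\rangle^{-\eta}$ times that kernel is at most $C\tau^{\eta/4-1}e^{-c_2\nu\tau/4}$, uniformly in $k$. Minkowski's inequality gives the second part. ∎

## 6. The energy functional

For $\kappa\ge1$ and $\xi\in\mathbb R$ define
$$J_\kappa f(y)=\mathrm{p.v.}\int_I\frac{i\kappa G_\kappa(y,y_1)}{y-y_1}f(y_1)\,dy_1,\qquad J_\kappa^\xi=e^{-i\xi y}J_\kappa e^{i\xi y}.$$

**Lemma 7.** *The operators $J_\kappa^\xi$ are self-adjoint on $L^2$. They are bounded on $L^2$, $H_0^1$ and $H^{-1}$, uniformly in $\kappa$ and $\xi$. Moreover,*
$$i([y,J_\kappa^\xi]f,f)=-\kappa\|e^{i\xi y}f\|_{-1,\kappa}^2,\qquad|([\bar u,J^\xi_\kappa]f,f)|\lesssim\varepsilon\|e^{i\xi y}f\|_{-1,\kappa}\|f\| .$$

*Proof.* We have
$$\kappa G_\kappa=\frac{\cosh\kappa(2-|y-y_1|)-\cosh\kappa(y+y_1)}{2\sinh2\kappa}.$$
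Extend $f$ by zero. The first term yields convolution with $i\phi(|z|)/z$, where $\phi\geq0$ is bounded and nonincreasing. This kernel has a bounded Fourier transform. The second term yields bounded multiples of $e^{-\kappa(1\mp y)}\mathcal He^{-\kappa(1\mp y)}$, where $\mathcal H$ is the Hilbert transform. So $J_\kappa$ is bounded on $L^2$.

Only the second term fails to commute with $\partial_y$. Thus, for $f\in H^1_0$,
$$\|[\partial_y,J_\kappa^\xi]f\|\lesssim\|\kappa e^{-\kappa\rho}f\|\lesssim\|f/\rho\|\lesssim\|f'\|.$$
Also $J^\xi_\kappa f(\pm1)=0$, since $G_\kappa(\pm1,\cdot)=0$. This proves boundedness on $H^1_0$, and on $H^{-1}$ by duality.

The identity follows from $[y,J_\kappa]=i\kappa G_\kappa$. The kernel of $[\bar u,J_\kappa]$ is $i\kappa G_\kappa$ times a difference quotient of $\bar u$, which is $O(\varepsilon)$ in $W^{1,\infty}$. Schur's test gives $\|[\bar u,J_\kappa]f\|_{1,\kappa}\lesssim\varepsilon\|f\|$. ∎

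Let $L_k=1+(|k|/\nu)^{1/3}$ and $\mathrm{sgn}\,0=0$. Define
$$M_k(t)=\mathrm{sgn}(k)\big(J_{\langle k\rangle}+J_{L_k}\big)+\int\mathrm{sgn}(k-l)\,J_1^{lt}\,\frac{dl}{\langle l\rangle^3},$$
$$Q_k=|k|\langle k\rangle\|W_k\|^2_{-1,\langle k\rangle}+|k|L_k\|W_k\|_{-1,L_k}^2+\int|k-l|\,\|e^{ilty}W_k\|_{-1,1}^2\frac{dl}{\langle l\rangle^3}.$$
Since $\partial_tJ_1^{lt}=-il[y,J_1^{lt}]$, Lemma 7 gives
$$\big((\partial_tM_k+ik[U,M_k])W_k,W_k\big)=-Q_k+O\big(\varepsilon|k|^{1/2}\|W_k\|Q_k^{1/2}\big).\tag{6.1}$$
The error occurs only on $\mathbb T$, where $|k|\le|k-l|\langle l\rangle$ for $l\ne k$.

The inequality $\|f\|^2\le\|f\|_{-1,L}\|f\|_{1,L}$ implies $\|f\|^2\le L^2\|f\|_{-1,L}^2+L^{-2}\|f'\|^2$. Taking $L=L_k$ gives
$$\mu_k\|W_k\|^2\lesssim Q_k+\nu\|W_k\|^2_{1,\langle k\rangle}.\tag{6.2}$$

We use $M_k$ only at late times and moderate frequencies. Put
$$\vartheta_k(t)=1_{t\ge T_0}\min\big(1,(2-|k|/k_0)_+\big),\qquad Z_k=W_k+\theta\vartheta_kM_kW_k,$$
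where $\theta=\theta(\eta)>0$ is small. Write $\iint$ for $\int_0^T\!\int dk\,dt$, and define $X=X(T)$ by
$$X^2=\sup_{t\le T}\int\|W_k\|^2dk+\iint\Big(\nu\|W_k\|_{1,\langle k\rangle}^2+|\dot\lambda|m_k\|\chi^{1/2}W_k\|^2+\vartheta_k\big(Q_k+\mu_k\|W_k\|^2\big)\Big).$$
The function $X$ is continuous and $X(0)=0$. Since $\nu k_0^2=1/T_0$, and by (5.5),
$$\iint_{\{\vartheta_k<1\}}\|W_k\|^2\lesssim T_0X^2,\qquad\iint d_k\big(\|W_k\|^2+N_k^2\big)\lesssim X^2.\tag{6.3}$$

The rate at which the layer can amplify mode $k$ will turn out to be
$$\Theta_k(t)=Ra(t)\,n_k^{1-2\eta}.$$
The next lemma shows that the weight absorbs it.

**Lemma 8.** *We have*
$$\iint\vartheta_k\big(\varepsilon a\langle k\rangle+\Theta_k+|\dot\lambda|m_k\big)\|W_k\|^2\lesssim\nu^{1/200}X^2,\tag{6.4}$$
$$\iint\Theta_k\big(N_k^2+\|q_kZ_k\|^2\big)\lesssim(K^{-1/2}+\nu^{1/200})X^2.\tag{6.5}$$

*Proof.* Where $\vartheta_k\ne0$, we have $n_k=\nu^{1/2}\langle k\rangle\lesssim\nu^{3/40}$ and $\varepsilon a\langle k\rangle\le\Theta_k$. There, both $Ra$ and $(Ra)^{1+2\eta}$ are at most $\nu^{-1/60-\eta}$.

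If $|k|\ge1$, then $n_k^{2/3}\lesssim\mu_k$, so
$$\Theta_k+|\dot\lambda|m_k\lesssim K\nu^{1/120-2\eta}\mu_k\le\nu^{1/200}\mu_k.$$
If $|k|\le1$, the left side is at most $\nu^{1/4}a$. This proves (6.4).

By (5.5) and (6.4), it suffices for (6.5) to bound $\iint\Theta_k\|q_kW_k\|^2$. We have
$$q_k^2\lesssim\chi+\langle\nu^{1/6}k\rangle^{-1}.$$
Since $n_k\le\nu^{1/3}\langle\nu^{1/6}k\rangle$, we get $\Theta_k\langle\nu^{1/6}k\rangle^{-1}\le\nu^{1/7}a$. This handles the second term. For the first term we use
$$\Theta_k\le K^{-1/2}\big(\nu\langle k\rangle^2+|\dot\lambda|m_k\big).$$
This is clear if $Ra\le K^{-1/2}n_k^{1+2\eta}$. Otherwise
$$\Theta_k\le\Theta_k\big(K^{1/2}Ra\,n_k^{-1-2\eta}\big)^{2\eta}\le K^{\eta-1}|\dot\lambda|m_k.\qquad∎$$

Now differentiate $(W_k,Z_k)$, using
$$(\partial_t+ikU)W_k=\nu\rho^\alpha A_k\Delta_kw_k-|\dot\lambda|\chi m_kW_k+c_1\beta_kW_k-\rho^\alpha A_kF_k .$$
For small $\theta$ and $t\neq T_0$, Lemmas 3 and 7 and (6.1) give
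$$\begin{aligned}&\frac d{dt}(W_k,Z_k)+c\nu\|W_k\|_{1,\langle k\rangle}^2+2|\dot\lambda|m_k\|\chi^{1/2}W_k\|^2+\tfrac\theta2\vartheta_kQ_k\\&\qquad\le C\big(c_1\beta_k+\vartheta_k|\dot\lambda|m_k+\vartheta_k\varepsilon^2|k|\big)\|W_k\|^2-2\mathrm{Re}(\rho^\alpha A_kF_k,Z_k).\end{aligned}$$
At $t=T_0$ the energy jumps by $O(\theta)\|W_k\|^2$. For small $\theta$ this is absorbed by the supremum in $X$. Also $\varepsilon^2|k|\le\nu^{1/6}\mu_k$. Integrating and using (6.2)–(6.4), we obtain
$$X^2\lesssim(c_1+\nu^{1/200})X^2+\mathcal I[F],\qquad\mathcal I[F]:=\int_0^T\Big|\mathrm{Re}\int(\rho^\alpha A_kF_k,Z_k)\,dk\Big|\,dt.\tag{6.6}$$

## 7. The forcing terms

We estimate the terms of (5.1) in order. By (4.5), $\mathcal I[\mathcal E]\lesssim\varepsilon\nu^{1/3-2\eta}X$.

### 7.1 Transport

With $\nabla_j=(ij,\partial_y)$,
$$\rho^\alpha A_k\,\tilde u_l\cdot\nabla_jw_j=\tilde u_l\cdot\nabla_jW_j+\Big(\frac{A_k}{A_j}-1\Big)\tilde u_l\cdot\nabla_jW_j-\frac{A_k}{A_j}\tilde u_l^2W_j\,\partial_y\log(\rho^\alpha A_j).$$

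First pair this with $W_k$. The first term contributes zero, because $\tilde u$ is real and divergence free. By (A1)–(A3) and (4.2), the other two have norm at most
$$C\langle l\rangle\langle\beta_lt\rangle a_l\big(\|W_j\|+\nu^{1/6}\|W_j\|_{1,\langle j\rangle}\big).$$
For the term $\beta_lt\,1_{|j|\le\langle l\rangle}$ of (A3), we used $|j|\le\langle l\rangle$ in the $x$-derivative and $\beta_lt/\langle t\rangle\lesssim\nu^{1/3}$ in the $y$-derivative. By (4.1), the total is at most
$$C\varepsilon\big(\|a\|_{L^1}+\nu^{-1/3}\|a\|_{L^2}\big)X^2.$$

Next pair with $\theta\vartheta_kM_kW_k$. Here we use only
$$\|\rho^\alpha A_k\tilde u_l\cdot\nabla_jw_j\|\lesssim a_l\big(|j|\|W_j\|+\langle t\rangle^{-1}\|W_j\|_{1,\langle j\rangle}\big).$$
The second term contributes $O(RT_0^{\eta-3/2}X^2)=O(\nu^{1/20}X^2)$.

The function $k\mapsto\vartheta_k|k|$ is $3$-Lipschitz, so $\vartheta_k|j|\le\min(\vartheta_j|j|,\vartheta_k|k|)+4|l|$. Hence the first term contributes at most $C\iint\varepsilon a(1+\vartheta_k|k|)\|W_k\|^2$. With (6.4),
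$$\mathcal I[\tilde u\cdot\nabla w]\lesssim(\varepsilon\nu^{-1/3}+\nu^{1/200})X^2.$$

### 7.2 Interaction with the boundary layer

Observe that $|\partial_y\psi_j^w|+|j||\psi_j^w|/\rho\lesssim\langle j\rangle q_j^2P_j$. Therefore (4.2) and (4.3) give
$$A_k\big|\tilde u_l\cdot\nabla_jb_j+v_j\cdot\nabla_l\omega_l^S\big|\lesssim\frac{\langle l\rangle a_l\langle j\rangle}{\rho+\sqrt\nu}\;q_j\,A_j\big(q_jP_j+q_j^{-1}B_j\big).$$
Use $(\rho+\sqrt\nu)^{-1}\le\nu^{-\gamma/2}\rho^{\gamma-1}$, with $\gamma=2\eta$ if $n_j<1$ and $\gamma=1$ otherwise. In both cases
$$\nu^{-\gamma/2}\langle j\rangle^{1-\gamma}=\nu^{-1/2}n_j^{1-2\eta}.$$
Also $q_j\le\langle l\rangle^{1/2}q_k$ and $n_j\le\langle l\rangle n_k$. By (5.2) and (5.3), the pairing with $\rho^\alpha Z_k$ is at most
$$C\nu^{-1/2}\langle l\rangle^2a_l\;n_j^{1/2-\eta}N_j\;n_k^{1/2-\eta}\|q_kZ_k\| .$$
Young's inequality, (4.1) and (6.5) give
$$\mathcal I[\tilde u\cdot\nabla b+v\cdot\nabla\omega^S]\lesssim\iint\Theta_k\big(N_k^2+\|q_kZ_k\|^2\big)\lesssim(K^{-1/2}+\nu^{1/200})X^2 .$$

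### 7.3 Echoes

We have
$$v_j\cdot\nabla_l\omega_l^E=il\,v_j^1\omega_l^E-ij(\psi_j^b+\psi_j^w)e^{-ilty}f_l.$$
Lemma 6 with $\gamma=\sigma=1$, together with (2.1), gives
$$\|\rho^\alpha A_jv_j^1\|\lesssim Y_j,\qquad\|\rho^\alpha A_j\,j\psi_j^b\|\lesssim\frac{|j|\delta_j}{\langle j\rangle}N_j\lesssim\nu^{1/3}N_j,\qquad\|\rho^\alpha A_j\,j\psi_j^w\|\lesssim\frac{\|W_j\|}{\langle j\rangle}.\tag{7.1}$$
By (4.4), (4.1) and (5.5), the terms with $v^1$ and $\psi^b$ contribute at most
$$C\varepsilon\iint\langle\nu^{1/3}t\rangle^{-3/2}\|W_k\|^2\lesssim\varepsilon\nu^{-1/3}X^2.$$

For the term with $\psi^w$ there are three regions.

*If $t\le T_0$,* then (7.1) and (4.4) give the bound $C\varepsilon T_0^2X^2$.

*If $\max(|j|,|k|)>k_0$,* then $\langle j\rangle^{-1}\le\langle l\rangle/k_0$. The same estimates give $C\varepsilon\nu^{-2/3}k_0^{-1}X^2$.

*Otherwise* $\vartheta_j=\vartheta_k=1$. Lemma 7 gives $\|e^{ilty}Z_k\|_{-1,1}\lesssim\|e^{ilty}W_k\|_{-1,1}$. By (A2), (4.4) and (5.4),
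$$|j|\Big|\Big(\frac{A_k}{A_j}f_l\,\rho^\alpha A_j\psi_j^w,\ e^{ilty}Z_k\Big)\Big|\lesssim\frac{\varepsilon\nu^{-1/3}}{\langle l\rangle^4}\Big(|j|\|W_j\|^2_{-1,\langle j\rangle}+|k-l|\|e^{ilty}W_k\|_{-1,1}^2\Big).$$
After integration, the two terms are controlled by $Q_j$ and $Q_k$.

Since $T_0^2\le\nu^{-1/3}\le k_0$, we conclude that
$$\mathcal I[v\cdot\nabla\omega^E]\lesssim\varepsilon\nu^{-1/3}X^2 .$$

### 7.4 The mean flow

These terms occur only for integers $k\neq0$, where $d_k\ge\nu^{1/3}$. By $|\bar u|\lesssim\varepsilon\rho$, (5.3) and (7.1),
$$\|\rho^\alpha A_k(ik\bar ub_k+v_k^2\bar u'')\|\lesssim\varepsilon(\|W_k\|+N_k).$$
So (6.3) gives $\mathcal I[\bar u\partial_xb+v^2\bar u'']\lesssim\varepsilon\nu^{-1/3}X^2$.

### 7.5 The quadratic term

Lemma 6 gives
$$\|\rho^{\alpha+2\eta}A_k\varpi_k\|+\|\rho^\eta A_kv_k^1\|_{L^\infty}\lesssim Y_k.\tag{7.2}$$
Put $\Gamma_k=\|\rho^{-2\eta}A_kv_k^2\|_{L^\infty}$. We claim that
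$$\iint\Gamma_k^2\lesssim\nu^{-2\eta}T_0X^2.\tag{7.3}$$

For $\psi^w$ on $\rho\ge\nu$, use (5.4) and the bound $|f|\le\rho^{1/2}\|f'\|$ on $H^1_0$. For $\psi^w$ on $\rho\le\nu$, use the first bound of (5.2). For $\psi^b$, use (5.3) with $\sigma=1-2\eta$. Together these give
$$\Gamma_k\lesssim\nu^{-\eta}|k|\|W_k\|_{-1,\langle k\rangle}+\nu^{1/2}|k|\|W_k\|+|k|\delta_k^{1-2\eta}N_k .$$
Now $k^2\|W_k\|^2_{-1,\langle k\rangle}\le\min(Q_k,\|W_k\|^2)$. Also $|k|\delta_k\le\min(1,\mu_k)$, so
$$k^2\delta_k^{2-4\eta}\le\nu^{-2\eta}\mu_k\lesssim\nu^{-2\eta}T_0d_k.$$
Thus (7.3) follows from (6.3).

Write $v\cdot\nabla\varpi=\partial_x(v^1\varpi)+\partial_y(v^2\varpi)$. By (A2), the lower of the two frequencies in each product carries a factor $\langle\nu^{1/6}\,\cdot\,\rangle^{-1}$. This factor has $L^2$ norm $O(\nu^{-1/12})$.

In the second term, integrate by parts and use Hardy's inequality. By (7.2), (7.3) and (5.5),
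$$\mathcal I[\partial_y(v^2\varpi)]\lesssim\nu^{-1/12}\|\Gamma\|_{L^2_{t,k}}\|Y\|_{L^\infty_tL^2_k}\,\nu^{-1/2}X\lesssim\nu^{-7/12-2\eta}T_0^{1/2}X^3 .$$

In the first term, (7.2) leaves the factor $|k|\|\rho^{-3\eta}Z_k\|$. Splitting at $\rho=\nu$ and using (2.1),
$$|k|\|\rho^{-3\eta}Z_k\|\lesssim\nu^{-3\eta}|k|\big(\|W_k\|+\nu\|W_k'\|\big)\lesssim\nu^{-1/2-3\eta}T_0^{1/2}d_k^{1/2}\big(d_k^{1/2}\|W_k\|+\nu^{1/2}\|W_k'\|\big).$$
Since $d_k\lesssim\max(d_j,d_l)$, the outer factor $d_k^{1/2}$ can be placed on the higher frequency. By (6.3) and (5.5),
$$\mathcal I[\partial_x(v^1\varpi)]\lesssim\nu^{-7/12-3\eta}T_0^{1/2}\|Y\|_{L_t^\infty L_k^2}\|d^{1/2}Y\|_{L^2_{t,k}}X\lesssim\nu^{-7/12-4\eta}T_0^{1/2}X^3.$$

## 8. Proof of Theorem 2

Note that $\nu^{-7/12}T_0^{1/2}=\nu^{-79/120}$. Inserting Section 7 into (6.6) gives
$$X^2\le C\varepsilon\nu^{1/3-2\eta}X+C\big(c_1+K^{-1/2}+\varepsilon\nu^{-1/3}+\nu^{1/200}\big)X^2+C\nu^{-79/120-4\eta}X^3,$$
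where $C$ depends only on $\eta$. Choose $c_1$, $K^{-1}$, $c_0$ and then $\nu_0$ so small that the middle term is at most $X^2/2$. We have
$$\nu^{-79/120-4\eta}\cdot\varepsilon\nu^{1/3-2\eta}\le\nu^{1/120-6\eta},$$
which tends to $0$ with $\nu$. Since $X$ is continuous and $X(0)=0$, it follows that
$$X(T)\le4C\varepsilon\nu^{1/3-2\eta}\qquad\text{for all }T .$$

**Proof of (1.4).** The vorticity bound follows from (7.2) and (5.5), since $\alpha+2\eta=\frac12+\eta$. Lemma 6 with $\gamma=1-\alpha$ gives
$$\|A_kv_k\|\lesssim\langle k\rangle^{-1/2}Y_k,\tag{8.1}$$
and hence the $L^2$ bound on $v$.

For the $L^\infty$ bound, use $e^{c_1\beta_kt}\le\langle\nu^{1/6}k\rangle^{-1}A_k$ and Cauchy–Schwarz in $k$, which costs $\nu^{-1/12}$. Lemma 6 gives $A_k(P_k+|k\psi_k^b|)\lesssim Y_k$. For the remaining component $\partial_y\psi^b_k$, use (3.2) and
$$e^{c_1\beta_kt-c_2\mu_k\tau}|Sw_k(t-\tau)|\lesssim\langle\nu^{1/6}k\rangle^{-1}\|W_k(t-\tau)\|.$$
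The rest of the kernel in (3.2) does not depend on $k$ and has integral $O(\nu^{-\eta})$. This proves (1.4).

**Proof of (1.2) and (1.3).** By Lemma 5 and the decay of $\bar u$ under the heat flow, both estimates hold for $u^{app}$. For $v$, the supremum in (1.2) follows from (1.4). So does (1.3), because
$$\nu^{1/3-3\eta}e^{-c_1\nu^{1/3}t/2}\lesssim\langle t\rangle^{-1+9\eta}.$$
Finally, by (8.1), (2.1) and (6.3),
$$\|\partial_xv\|_{L^2L^2}^2\lesssim\iint|k|Y_k^2\lesssim\nu^{-1/2}T_0^{1/2}X^2\lesssim\varepsilon^2 .\qquad∎$$
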